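# On the detachment of a shock from a wedge and the instability of the strong oblique shock

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time-dependent potential flow of a polytropic gas onto a wedge, starting either from a uniform stream or from a plane shock through the tip. We give a necessary and sufficient condition for the existence of a global self-similar solution with a detached bow shock, for all adiabatic exponents, Mach numbers and wedge angles. There are two consequences. First, a uniform stream produces such a solution exactly when no steady attached shock exists. This solves the Prandtl–Meyer problem beyond the detachment angle. Second, every steady strong shock is a limit of initial data whose global solutions leave it: the shock runs upstream at a positive speed, and the gas comes to rest on every bounded set.

## §1. Introduction

A uniform supersonic stream can be turned along a wedge of half-angle $\theta$ by a straight attached shock only if $\theta$ does not exceed the detachment angle $\theta_d$. For $\theta<\theta_d$ there are two such shocks, a weak one and a strong one. Courant and Friedrichs [9, p. 317] record the belief that the strong one is unstable, and the lack of a proof. Li, Xu and Yin [17] showed that, for a slender wedge and a fast stream, the steady 3-D problem for an attached strong shock is overdetermined.

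A result of this kind indicates what cannot happen, but it does not produce the flow that replaces the attached shock. The same gap exists for $\theta>\theta_d$, where the shock is expected to detach. In this paper we construct the detached flow, globally in time, in both situations.

We use the potential flow equations
$$
\partial_t\rho+\operatorname{div}(\rho\nabla\Phi)=0,\qquad \partial_t\Phi+\tfrac12|\nabla\Phi|^2+h(\rho)=\tfrac12q_\infty^2+h(\rho_\infty),\tag{1.1}
$$
where $c^2=\rho^{\gamma-1}$, $h=c^2/(\gamma-1)$ and $\gamma>1$. The incoming stream has density $\rho_\infty$, sound speed $c_\infty$ and velocity $q_\infty e_1$. By symmetry we work in $\Lambda=\{x\in\mathbb R^2:\theta<\arg x<\pi\}$, where $0<\theta<\pi/2$, with the slip condition on $\partial\Lambda$. The two sides of $\Lambda$ are called the wall and the axis. Put
$$
e_w=(\cos\theta,\sin\theta),\quad n=(-\sin\theta,\cos\theta),\quad \nu(\alpha)=(\cos\alpha,-\sin\alpha),\quad \tau(\alpha)=(\sin\alpha,\cos\alpha).
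$$

Consider a shock across which the normal velocity of the incoming gas drops by $w>0$. The relative normal speeds $U$ and $V=U-w$ on its two sides, and the density $\rho$ behind it, satisfy
$$
\rho V=\rho_\infty U,\qquad h(\rho)+\tfrac12V^2=h(\rho_\infty)+\tfrac12U^2,\qquad \rho>\rho_\infty.\tag{1.2}
$$
These relations determine $U$, $V$ and $\rho$ as functions of $w$ (Lemma 2.1). For $0\le a\le\frac\pi2-\theta$, a plane shock with normal $\nu(a)$ turns the stream parallel to the wall when its jump equals
$$
w_a=\frac{q_\infty\sin\theta}{\sin(\theta+a)}.
$$
The velocity behind it is then $u_a=q_ae_w$, where $q_a=q_\infty\sin a/\sin(\theta+a)$. We write $U_a,V_a,\rho_a,c_a$ for the other quantities. This shock moves upstream with normal speed
$$
k(a)=U_a-q_\infty\cos a .
$$
The function $k$ is positive at $a=0$ and at $a=\frac\pi2-\theta$. Its zeros are the steady attached shocks. If there are any, the smallest zero $a_s$ gives the steepest one, which is the strong shock.

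We solve (1.1) with the initial data
$$
(\rho,\Phi)(0,x)=\begin{cases}(\rho_\infty,\ q_\infty x_1),& x\cdot\nu(a)<0,\\ (\rho_a,\ u_a\cdot x),& x\cdot\nu(a)>0.\end{cases}\tag{1.3}
$$
For $a=a_s$ this is the steady strong shock. For $a=\frac\pi2-\theta$ the second region is empty, and (1.3) is the uniform stream. That case is the Prandtl–Meyer problem of [1, 14].

Let $\xi=x/t$, $\zeta=\xi-q_\infty e_1$, $\Phi=t\phi(\xi)$ and $\Psi=q_\infty\xi_1-\phi$. The pseudo-velocity is $v=D\phi-\xi=-\zeta-D\Psi$. Bernoulli's law becomes
$$
c^2=c_\infty^2+(\gamma-1)\big(\Psi+\tfrac12|\zeta|^2-\tfrac12|v|^2\big),\tag{1.4}
$$
and conservation of mass with the slip condition becomes
$$
\int_\Lambda(\rho\, v\cdot D\eta-2\rho\eta)\,d\xi=0\qquad\text{for all }\eta\in C_c^\infty(\mathbb R^2).\tag{1.5}
$$
The incoming stream is $\Psi=0$. The state behind the plane shock is $\Psi=\ell_a$, where
$$
\ell_a(\xi)=w_a\big(k(a)+\xi\cdot\nu(a)\big)=w_a\big(U_a+\zeta\cdot\nu(a)\big).
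$$
Let $S=\{\ell_a=0\}$. The *sonic arc* $\Sigma$ is the arc of the circle $|\xi-u_a|=c_a$ that runs counterclockwise from the wall point $P_2=u_a+c_ae_w$ to its first intersection $P_1$ with $S$. The tip is denoted by $O$.

**Definition 1.1.** A *detached solution* is a Lipschitz solution $\Psi$ of (1.4)–(1.5) with the following structure.

1. A $C^1$ curve $\Gamma=\{\xi_1=f(\xi_2)\}$ joins a point $P_0=(-\sigma,0)$, $\sigma>0$, to $P_1$ through $\Lambda$, and is tangent to $S$ at $P_1$. Together with $\Sigma$, $\Sigma_0=[P_0,O]$ and $\Sigma_w=[O,P_2]$ it bounds a domain $\Omega$.
2. $\Psi=0$ upstream of the curve formed by $\Gamma$ and the ray of $S$ beyond $P_1$. Downstream of this curve and outside $\Omega$, $\Psi=\ell_a$.
3. $\Psi\in C^2(\Omega)\cap C^1(\overline\Omega\setminus\Sigma)$ and $\Psi>0$ in $\overline\Omega\setminus\Gamma$. Moreover $|v|<c$ in $\overline\Omega\setminus\Sigma$, and the entropy condition $\rho>\rho_\infty$ holds on $\Gamma\setminus\{P_1\}$.

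Such a $\Psi$ equals $\max(\ell_a,0)$ outside a bounded set. It therefore gives a weak solution of (1.1), (1.3) for all $t>0$.

Our main result is the following.

**Theorem 1.1.** *Let $\gamma>1$, $\rho_\infty,q_\infty>0$, $0<\theta<\frac\pi2$ and $0<a\le\frac\pi2-\theta$. A detached solution exists if and only if*
$$
k(a')>0\qquad\text{for all }a'\in[0,a].\tag{1.6}
$$
*When (1.6) holds, there is one with these further properties.*

*(i) $f$ is convex, $f'(0)=0$, and $0<\sigma\le k(a)/\cos a$.*

*(ii) $\Psi$ is smooth in $\overline\Omega\setminus(\Sigma\cup\{O\})$, and $|D\phi(\xi)|\le C|\xi|^\kappa$ near $O$ for some $\kappa>0$.*

*(iii) The flow has no jump across $\Sigma$. More precisely, let $\psi=\ell_a-\Psi$. On every radial segment of length $d$ in $\overline\Omega$ that ends on $\Sigma$,*
$$
0\le\psi\le Cd^2,\qquad \int|D\psi|^2\,ds\le Cd^2 .
$$

**Theorem 1.2 (detachment criterion).** *For uniform initial data, a detached solution exists if and only if there is no steady attached shock. In particular one exists for every supersonic stream and every $\theta\in(\theta_d,\frac\pi2)$, and for every $\theta\in(0,\frac\pi2)$ when $q_\infty\le c_\infty$.*

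**Theorem 1.3 (instability of the strong shock).** *Let $q_\infty>c_\infty$ and $0<\theta\le\theta_d$, and let $a_s$ be the strong shock. For $0<\varepsilon<a_s$, take the data (1.3) with $a=a_s-\varepsilon$. They have the same incoming stream as the strong shock, and their shock angle and downstream state differ from it by $O(\varepsilon)$. For each such $\varepsilon$ there is a global solution whose shock crosses the axis at $x_1=-\sigma_\varepsilon t$ with $\sigma_\varepsilon>0$, and*
$$
\sup_{x\in\Lambda,\ |x|\le L}|\nabla\Phi(t,x)|\le C_\varepsilon(L/t)^{\kappa_\varepsilon}\longrightarrow0\qquad\text{as }t\to\infty,\ \text{for every }L>0 .
$$

**Remark 1.1.** The velocity of the strong shock solution vanishes nowhere. So Theorem 1.3 gives an order-one departure from it, by actual solutions, for arbitrarily small perturbations. It also shows that detached shocks occur on arbitrarily slender wedges. Regarded as independent of the coordinate along the edge, these flows solve the time-dependent 3-D problem as well.

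**Remark 1.2.** The results concern potential flow. As in [1, 14], the data are homogeneous in $x$, so the perturbation in Theorem 1.3 does not decay at infinity. We do not prove uniqueness. When (1.6) fails, we prove only that no solution as in Definition 1.1 exists.

We now describe the closest earlier work. For uniform data, Elling and Liu [14] constructed a self-similar solution with a supersonic weak shock at the tip. Bae, Chen and Feldman [1] reached every $\theta<\theta_d$. Theorem 1.2 treats the range $\theta>\theta_d$, in which we know of no earlier existence result. Elling [10, 11] proved nonexistence theorems for self-similar reflections of strong type and interpreted them as instability; see also [1, Appendices]. The linearized unsteady problem for the strong shock is studied in [3]. In the steady 2-D setting the strong shock is stable under suitable conditions at infinity [5, 20]. Steady detached shocks were constructed in [2, 8, 12].

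Next we comment on the proof. We move the sonic arc inward by a small distance $\delta$ and impose a Dirichlet condition there. An interior arc was also used in [14], with a different boundary condition. The cut-off problem is solved by continuation in $a$, starting from the normal shock $a=0$, which is an exact solution for every wedge. A partial hodograph transformation fixes the shock, as in [17, 18].

Several estimates adapt known ideas. These are the ellipticity principle of Elling and Liu [13], its version on the shock, and the separation of the shock from the upstream sonic circle, the last two being due to Chen and Feldman [6]. Convexity of self-similar shocks was studied in [7]. We prove the forms we need.

The main new point is a lower bound for the stand-off speed $\sigma$. The area covered by the velocity map is bounded, which bounds $\int|D^2\phi|^2$ near the tip. Under (1.6), on the other hand, each dyadic annulus between the radius $\sigma$ and a fixed radius contributes a definite amount to this integral.

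The paper is organized as follows. In §2 we collect facts on the shock relations and a maximum principle. In §3 we set up the cut-off problem. The a priori estimates occupy §4 and §5. The cut-off problem is solved in §6, and the theorems are proved in §7.

We use the following conventions. The sides $\Sigma_0,\Sigma_w,\Sigma,\Gamma$ include their endpoints. Repeated indices are summed, and subscripts on $\Psi,\phi,\psi$ denote derivatives. The disc of radius $r$ about $O$ is $B_r$.

## §2. Some preliminaries

**Lemma 2.1.** *For $w>0$, (1.2) has a unique solution, which is smooth in $w$. Put $H(w)=wU(w)$ and $H(0)=0$.*

*(i) The function $\mathbf p\mapsto H(|\mathbf p|)$ is convex on $\mathbb R^2$.*

*(ii) $0<V<c$ and $U^2\ge c_\infty^2(1+w/U)$. Moreover $U\to c_\infty$ as $w\to0$.*

*(iii) $N:=wU'(w)=(c^2-V^2)/J>0$, where $J=V+c^2/U$. Also $\rho'(w)>0$.*

**Proof.** With $Z=wU$ and $|\mathbf p|=w$, (1.2) is equivalent to
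$$
\frac{|\mathbf p|^2}{Z}+\frac{\rho_\infty}{h^{-1}\big(h(\rho_\infty)+Z-\frac12|\mathbf p|^2\big)}=1,\qquad Z>\tfrac12|\mathbf p|^2 .
$$
The left side has negative $Z$-derivative and decreases from $3$ to $0$. This gives a unique smooth root. The left side is also convex in $(Z,\mathbf p)$, because $1/h^{-1}$ is convex and decreasing. The closure of its sublevel set $\{\le1\}$ is the epigraph of $H(|\mathbf p|)$, which proves (i).

Let $\lambda=\rho/\rho_\infty>1$. Then
$$
U=\lambda V,\qquad V^2=\frac{2(h(\rho)-h(\rho_\infty))}{\lambda^2-1},\qquad c_\infty^2\log\lambda\le h(\rho)-h(\rho_\infty)\le c^2\log\lambda .
$$
Hence $V<c$. With $\epsilon=w/U=1-1/\lambda$ we obtain $U^2/c_\infty^2\ge(2\epsilon+\epsilon^2)/(2\epsilon-\epsilon^2)\ge1+\epsilon$. If $w\to0$, then $\lambda\to1$, and so $U\to c_\infty$.

Finally, differentiating (1.2) gives $\rho'/\rho=U'/U-(U'-1)/V$ and $c^2\rho'/\rho=wU'+V$. These imply (iii). ∎

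Set
$$
A=c^2I-v\otimes v,\qquad E=c^2-|v|^2,\qquad G=H(|D\Psi|)+\zeta\cdot D\Psi-\Psi .
$$
A detached solution satisfies
$$
\begin{cases}
A^{ij}\Psi_{ij}=0&\text{in }\Omega,\\
\partial_2\Psi=0&\text{on }\Sigma_0,\\
\partial_n\Psi=-q_\infty\sin\theta&\text{on }\Sigma_w,\\
\Psi=\ell_a&\text{on }\Sigma,\\
\Psi=0,\quad G=0&\text{on }\Gamma .
\end{cases}\tag{2.1}
$$
The equation is elliptic where $E>0$. Every $\ell_{a'}$ satisfies the condition on $\Sigma_w$, and satisfies $G\equiv0$.

On $\Gamma$ let $\nu$ be the inward unit normal and $\tau$ the unit tangent, oriented from $P_0$ to $P_1$. Then $D\Psi=w\nu$ with $w>0$. The condition $G=0$ says that $-\zeta\cdot\nu=U(w)$, which is (1.2). We have $v=V\nu+T\tau$ with $T=-\zeta\cdot\tau$. At $P_0$, $\nu=e_1$ and $T=0$. Tangential differentiation of $G=0$ gives
$$
\tau\cdot D^2\Psi\, b=0,\qquad b:=\zeta+H'(w)\nu=N\nu-T\tau .\tag{2.2}
$$

Let $(r,\vartheta)$ be polar coordinates centered at $u_a$, and let $\psi=\ell_a-\Psi$. Then $v=-re_r+D\psi$ and
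$$
E=c_a^2-r^2+(\gamma+1)\big(r\psi_r-\tfrac12|D\psi|^2\big)-(\gamma-1)\psi .\tag{2.3}
$$

The next lemma applies both to detached solutions and to the solutions of the cut-off problem in §3.

**Lemma 2.2.** *(i) Let $u\in C(\overline\Omega)\cap C^1(\overline\Omega\setminus\Sigma)\cap C^2(\Omega)$ satisfy $A^{ij}u_{ij}=0$ in $\Omega$, $\partial_nu=0$ on $\Sigma_w$ and $\partial_2u\ge0$ on $\Sigma_0$. Then $u$ attains its maximum either on $\Sigma$, or at a point of $\Gamma\setminus\Sigma$ where $Du=-\lambda\nu$ with $\lambda\ge0$.*

*(ii) Let $0\le a'\le\frac\pi2-\theta$. If the maximum of $\Psi-\ell_{a'}$ over $\overline\Omega$ is positive, it is attained on $\Sigma$.*

**Proof.** For $\epsilon>0$, the function $u+\epsilon\xi_2$ has positive inward normal derivative on $\Sigma_0$ and $\Sigma_w$. At $O$ it increases in the inward direction $e_2$. So its maximum lies on $\Gamma\cup\Sigma$. Letting $\epsilon\to0$ gives the same for $u$. At a maximum on $\Gamma\setminus\Sigma$ the tangential derivative vanishes; at $P_0$ this follows from $\tau=e_2$ and $\partial_2u\ge0$. This proves (i).

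Apply (i) to $u=\Psi-\ell_{a'}$, for which $\partial_2u=w_{a'}\sin a'\ge0$ on $\Sigma_0$. In the second alternative, $w_{a'}\nu(a')=(w+\lambda)\nu$. Thus $\nu=\nu(a')$ and $w\le w_{a'}$. At this point
$$
u=-\ell_{a'}=w_{a'}\big(U(w)-U_{a'}\big)\le0,
$$
which proves (ii). ∎

## §3. The cut-off problem and its reformulation

Fix $a^*\in(0,\frac\pi2-\theta]$ with $k>0$ on $[0,a^*]$. In §§3–6 we let $a\in[0,a^*]$. Constants $C$ depend only on $\gamma,\rho_\infty,q_\infty,\theta,a^*$, and $\delta>0$ is small in terms of these quantities.

In these sections $\Sigma$, $P_1$ and $P_2$ are defined as in §1, but with the radius $R=c_a-\delta$ in place of $c_a$. With $L_a=(R^2-V_a^2)^{1/2}$,
$$
P_1=u_a-V_a\nu(a)+L_a\tau(a),\qquad \zeta(P_1)=-U_a\nu(a)+L_a\tau(a).\tag{3.1}
$$
On $\Sigma$ we have $\theta\le\vartheta\le\frac\pi2-a+\arcsin(V_a/R)$. Hence, on $\Sigma$,
$$
e_r\cdot\tau(a)>0,\qquad e_\vartheta\cdot\nu(\alpha)=-\sin(\vartheta+\alpha)\le-C^{-1}\quad(0\le\alpha\le a).\tag{3.2}
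$$

Since $k(a)>0$, the axis, the wall, $\Sigma$ and $S$ bound a convex domain $\Omega^0$. Put $X=\chi e_\vartheta-(1-\chi)e_1$. Here $0\le\chi\le1$ is smooth in $(\xi,a)$, equals $1$ near the sonic arc, and is supported in a small neighborhood of that arc, independent of $\delta$. The field $X$ is tangent to the axis and to $\Sigma$, and $X\cdot n>0$ on the wall. By (3.2),
$$
X\cdot\nu(\alpha)\le-C^{-1}\qquad(0\le\alpha\le a).\tag{3.3}
$$
So the integral curves of $X$ foliate $\Omega^0$ and run from the wall to $S$.

Let $y\mapsto\Xi_a(s,y)$ be the integral curve starting at $sP_2$, with time rescaled so that it reaches $S$ at $y=1$. For a small $\epsilon_0>0$, $\Xi_a$ is a smooth diffeomorphism of $[0,1]\times[0,1+\epsilon_0]$ onto its image, and it depends smoothly on $a$.

We fix the shock by the partial hodograph transformation $Y=y/(y+\Psi)$, $z=y+\Psi$. Conversely, a function $z(s,Y)$ on the square $Q=(0,1)^2$ defines a domain $\Omega$ and a function $\Psi$ by
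$$
\xi=\Xi_a(s,Yz),\qquad \Psi=(1-Y)z .\tag{3.4}
$$
The sides $s=0$, $Y=0$, $s=1$, $Y=1$ correspond to $\Sigma_0,\Sigma_w,\Sigma,\Gamma$. Let $z_a$ be the smooth function that corresponds to $(\Omega^0,\ell_a)$.

For $p>2$ let $\mathcal X=\{\dot z\in W^{2,p}(Q):\dot z=0\text{ on }s=1\}$. Let $\mathcal O\subset\mathcal X\times[0,a^*]$ be the relatively open set of pairs $(z-z_a,a)$ for which
$$
z>0,\quad Yz<1+\epsilon_0,\quad \partial_Y(Yz)>0,\quad E>0,\quad \partial_1\Psi>0\qquad\text{on }\overline Q .\tag{3.5}
$$
Define
$$
\mathcal F(z-z_a,a)=\big(A^{ij}\Psi_{ij},\ \partial_2\Psi|_{s=0},\ (\partial_n\Psi+q_\infty\sin\theta)|_{Y=0},\ G|_{Y=1}\big),
$$
with all terms expressed in the variables $(s,Y)$. The third component vanishes at $s=1$, because $n$ is tangent to $\Sigma$ at $P_2$. Let $\mathcal Y$ be the subspace of $L^p(Q)\times W^{1-1/p,p}(0,1)^3$ defined by this restriction. Since $p>2$, the map $\mathcal F:\mathcal O\to\mathcal Y$ is smooth.

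Zeros of $\mathcal F$ solve (2.1). We call them *cut-off solutions*. The condition $G=0$ is oblique, because $b\cdot\nu=N>0$. By elliptic regularity [15, 19], a cut-off solution is analytic in $\Omega$ and smooth up to the boundary, except possibly at $O$ and $P_1$. Near $P_0$ and $P_2$ one first reflects $\phi$ evenly across the axis or the wall; this preserves the problem.

**Theorem 3.1.** *For every sufficiently small $\delta$ there is a cut-off solution with $a=a^*$, for some $p>2$.*

Throughout §4 and §5, $\Psi$ is an arbitrary cut-off solution. No constant there depends on $p$.

## §4. Monotonicity, shock strength and ellipticity

Put $b_a(\xi)=\zeta+H'(w_a)\nu(a)$, and let $N_a$ be the value of $N$ at $w_a$. By (3.1), $b_a(P_1)=N_a\nu(a)+L_a\tau(a)$. Since $N_aV_a<c_a^2-V_a^2$ by Lemma 2.1, for small $\delta$ we have
$$
b_a\cdot e_r=(L_a^2-N_aV_a)/R\ge C^{-1}\qquad\text{at }P_1 .\tag{4.1}
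$$

**Lemma 4.1.** *(i) $\psi\ge0$, $\Omega\subset\Omega^0$, $C^{-1}\le c\le C$ and $|D\Psi|\le C$.*

*(ii) On $\Sigma$, $D\psi=-\mu e_r$ with $0\le\mu\le C\delta$.*

*(iii) $b_a\cdot D\psi\ge\psi$ on $\Gamma$, and $D\psi(P_1)=0$.*

*(iv) If $a=0$, then $\psi\equiv0$.*

**Proof.** Lemma 2.2(ii) with $a'=a$ gives $0\le\Psi\le\ell_a$, and hence $\Omega\subset\Omega^0$. The bounds in (i) follow from (1.4) and $|v|<c$. Part (ii) follows from $\psi\ge0$, $\psi|_\Sigma=0$, (2.3) and $E>0$.

By convexity, $H(|D\Psi|)\ge H(w_a)-H'(w_a)\nu(a)\cdot D\psi$. Subtracting the relations $G=0$ for $\Psi$ and for $\ell_a$ gives the inequality in (iii). At $P_1$ it reads $-\mu\, b_a\cdot e_r\ge0$, so $\mu=0$ by (4.1).

If $a=0$, Lemma 2.2(i) applies to $\psi$. At a positive maximum on $\Gamma$ we would have $w_ae_1=(w-\lambda)\nu$. Since $\nu\cdot e_1>0$, this forces $\nu=e_1$ and $w\ge w_a$. Then $\psi=w_a(U_a-U(w))\le0$, a contradiction. ∎

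By (3.5) we can write $D\Psi=|D\Psi|\,\nu(\alpha)$ in $\overline\Omega$, with $|\alpha|<\pi/2$. On $\Sigma_0$, $\alpha=0$. On $\Sigma$, $D\Psi=w_a\nu(a)+\mu e_r$, so (3.2) gives $a-C\delta\le\alpha\le a$. Let $m=\min_\Sigma\alpha$.

**Lemma 4.2.** *We have $\min(0,m)\le\alpha\le a$ in $\overline\Omega$. The set $\Gamma'=\Gamma\cap\{\alpha<m\}$ is an initial piece of $\Gamma$, possibly empty, and $\alpha$ is nondecreasing along it. The minimum of $\partial_1\Psi$ is attained on $\Gamma\cup\Sigma\cup\{O\}$.*

**Proof.** By Lemma 4.1(iv) we may assume $a>0$. Then $\Psi$ is not affine, since $\ell_a$ violates the condition on $\Sigma_0$.

**Step 1. Directional derivatives.** Let $e$ be a unit vector. The equation gives $|D^2\Psi|\le\text{const}\cdot|D\partial_e\Psi|$. Hence $\partial_e\Psi$ solves a linear elliptic equation with locally bounded coefficients and no zeroth-order term. By analyticity it is not locally constant. So it has no interior local extremum, and at a local extremum in the relative interior of a side, Hopf's lemma gives $D^2\Psi\ne0$.

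At such a boundary extremum, with tangent $\tau$, we have $\tau\cdot D^2\Psi\,e=0$. The boundary condition gives $\tau\cdot D^2\Psi\,e'=0$, where $e'$ is the normal on $\Sigma_0$ and $\Sigma_w$, and $e'=b$ on $\Gamma$. If $e$ and $e'$ are independent, then $D^2\Psi\,\tau=0$, and the equation forces $D^2\Psi=0$. Thus a local extremum in the relative interior of these three sides requires $e\parallel e'$. Taking $e=e_1$ proves the last assertion.

**Step 2. The angle.** A local extremum of $\alpha$, with value $\alpha_0$, is a local extremum of
$$
\partial_{\tau(\alpha_0)}\Psi=|D\Psi|\sin(\alpha_0-\alpha).
$$
At that point $\tau(\alpha_0)\perp D\Psi$. On $\Gamma$ this vector is tangent, so it is not parallel to $b$. On $\Sigma_w$ it is not parallel to $n$, since $\partial_n\Psi\neq0$. Therefore all local extrema of $\alpha$ lie on $\Sigma_0\cup\Sigma$. This gives the bounds on $\alpha$.

If $m\le0$, then $\Gamma'$ is empty. Let $m>0$, so that $\alpha\ge0$. Suppose $\xi'$ precedes $\xi''$ on $\Gamma$ and
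$$
\alpha(\xi'')<\lambda<\min\{\alpha(\xi'),m\}
$$
for some $\lambda$. The component of $\{\alpha>\lambda\}$ in $\overline\Omega$ that contains $\xi'$ contains a local maximum, so it meets $\Sigma$. The component of $\{\alpha<\lambda\}$ that contains $\xi''$ contains a local minimum, so it meets $\Sigma_0$. We obtain disjoint paths from $\xi'$ to $\Sigma$ and from $\xi''$ to $\Sigma_0$. This is impossible, because $\Sigma_0,\xi',\xi'',\Sigma$ occur in this order on $\partial\Omega$. ∎

Thus $\Gamma$ is a uniformly Lipschitz graph $\xi_1=f(\xi_2)$ with $f'=\tan\alpha$. Since $\tau\cdot n=\cos(\alpha+\theta)\ge0$,
$$
\xi\cdot n\ge\sigma\sin\theta\qquad\text{on }\Gamma,\tag{4.2}
$$
where $\sigma=|P_0|$. On $\Gamma\setminus\Gamma'$, which ends at $P_1$, we have $|\alpha-a|\le C\delta$. Hence $|U-U_a|\le C\delta$ there.

**Lemma 4.3.** *$w\ge C^{-1}$ on $\Gamma$, and $\partial_1\Psi\ge C^{-1}$ in $\overline\Omega$.*

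**Proof. Step 1. Distance from the upstream sonic circle.** Let $\varrho=|\zeta|$. In $\overline\Omega$ we have $\varrho\ge\varrho_*:=q_\infty\sin\theta$. For $0<\epsilon\le\epsilon_1\le1$ put $s=c_\infty+\epsilon-\varrho$ and $K_\epsilon=\overline\Omega\cap\{s\ge0\}$. Define $g=g_\epsilon(s)$ by
$$
g(0)=0,\qquad g'(s)=K_1\epsilon^{1/4}(s+\epsilon)^{3/4}e^{K_2s}.
$$
We choose $K_1$ and $K_2$ large, and then $\epsilon_1$ small. Note that $g'\ge K_1\epsilon$, and that $g,g'\to0$ uniformly on $K_\epsilon$ as $\epsilon\to0$.

We claim that $\Psi>g$ on $K_\epsilon$ for all $\epsilon<\epsilon_1$. This holds for very small $\epsilon$, because $\varrho\ge U>c_\infty$ on $\Gamma$ and $\Psi>0$ elsewhere. If the claim fails, there is a first $\epsilon$ for which $\Psi\ge g$ on $K_\epsilon$ with equality at some point. We exclude each possible location of this point.

*On $\Sigma$.* Here $\Psi\ge w_a(U_a-c_\infty-\epsilon)\ge C^{-1}>g$.

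*On $\Sigma_w$.* Here $\partial_n(\Psi-g)\le-\varrho_*+g'<0$, which is impossible at a minimum.

*On $\Gamma$.* Here $s=0$, and $\Gamma$ is tangent to the circle $\varrho=c_\infty+\epsilon$. So $U=c_\infty+\epsilon$ and $w\ge g'(0)=K_1\epsilon$. But Lemma 2.1(ii) gives $w\le C\epsilon$, a contradiction for large $K_1$.

*At any other point.* Here $s>0$, $D\Psi=Dg$ and $D^2\Psi\ge D^2g$. This is also true on $\Sigma_0$, where both normal derivatives vanish. Then $v=-(\varrho-g')\zeta/\varrho$, and the equation gives $Eg''\le c^2g'/\varrho$. By (1.4), $g'<\varrho_*$ and the choice of $K_1$,
$$
E\ge c_\infty^2-\varrho^2+\varrho g'\ge(c_\infty+\varrho)(s-\epsilon)+\varrho_*K_1\epsilon\ge(c_\infty+\varrho)(s+\epsilon).
$$
Since $g''/g'=\frac3{4(s+\epsilon)}+K_2$, it follows that
$$
\varrho(c_\infty+\varrho)\big(\tfrac34+K_2s\big)\le c^2=c_\infty^2+o(1)\qquad(\epsilon\to0).
$$
If $\varrho\ge0.9c_\infty$, the left side exceeds $1.2c_\infty^2$. If $\varrho<0.9c_\infty$, then $s>0.1c_\infty$, and the same is true for large $K_2$. This is a contradiction.

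The claim follows, and it implies $|\zeta|\ge c_\infty+\epsilon_1$ on $\Gamma$.

**Step 2. The minimum of $U$.** Along $\Gamma$ we have $dU=-T\,d\alpha$. Among the minimum points of $U$ on $\overline{\Gamma'}$, choose one where $|T|$ is least.

Suppose that it is an inner point of $\Gamma'$ and $T\ne0$. Move forward if $T>0$ and backward if $T<0$. By Lemma 4.2, $U$ does not increase, so $U$ and $\alpha$ are constant. The shock is then straight there, and $|T|$ strictly decreases. This contradicts the choice of the point.

So either $T=0$, in which case $U=|\zeta|\ge c_\infty+\epsilon_1$, or the point lies in $\Gamma\setminus\Gamma'$, where $U\ge U_a-C\delta$. Hence $U\ge c_\infty+C^{-1}$ on $\Gamma$, and $w\ge C^{-1}$ by Lemma 2.1.

Finally, the boundary conditions give $D\Psi(O)=q_\infty e_1$. The bound for $\partial_1\Psi$ now follows from Lemmas 4.1(ii) and 4.2. ∎

In particular $U$, $V$, $N$ and $c^2-V^2$ lie between positive constants on $\Gamma$.

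**Lemma 4.4.** *$E\ge\delta/C$ in $\overline\Omega$. For each $d>0$ there is $\eta(d)>0$, independent of $\delta$, such that $E\ge\eta(d)$ at all points at distance at least $d$ from $\Sigma$.*

**Proof. Step 1.** Let $\chi$ be smooth, with $|D\chi|+|D^2\chi|\le\eta$ and with zero normal derivative on $\Sigma_0$ and $\Sigma_w$. We show that, if $\eta\le C^{-1}$, then $E-\chi$ cannot attain its minimum at a point outside $\Sigma$ where $E\le\eta$.

Such a point is neither $O$, where $E=c^2$, nor $P_0$, where $E=c^2-V^2$. From (1.4),
$$
Dc^2=-(\gamma-1)D^2\phi\,v,\qquad DE=2v-(\gamma+1)D^2\phi\,v .\tag{4.3}
$$

*Case (a): the point is not on $\Gamma$.* Then $DE=O(\eta)$ and $A^{ij}\partial_{ij}E\ge-C\eta$. On $\Sigma_0$ and $\Sigma_w$ this uses that $E$ extends evenly. Rotate the axes so that $v=(|v|,0)$ at the point. The equation gives $\Delta\phi=|v|^2c^{-2}\phi_{11}$, and its derivative gives
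$$
v_kA^{ij}\phi_{ijk}=|v|^2\Big[\Big(2+(\gamma-1)\frac{|v|^2}{c^2}\Big)\phi_{11}^2-2\phi_{11}+2\phi_{12}^2\Big].
$$
By (4.3), $\phi_{11}=\frac2{\gamma+1}+O(\eta)$. Also $|v|^2/c^2=1+O(\eta)$. So the right side is at least $-C\eta$. Differentiating (4.3) and using $Dv=D^2\phi-I$, we find
$$
A^{ij}\partial_{ij}E=-2\operatorname{tr}A-(\gamma+1)\big(A^{ij}\phi_{ik}\phi_{kj}+v_kA^{ij}\phi_{ijk}\big)\le-2c^2+C\eta .
$$
This is a contradiction.

*Case (b): the point is on $\Gamma$.* Then $\partial_\tau E=O(\eta)$ and $\partial_\nu E\ge-\eta$. Put $K=c^2-V^2$, so that $T^2=K-E\ge C^{-1}$. Write $\phi_{\tau\tau}=K\lambda$. By (2.2) and the equation,
$$
\phi_{\nu\tau}=TJ\lambda,\qquad \phi_{\nu\nu}=\big(2VJ-V^2+O(\eta)\big)\lambda .
$$
By (4.3), $\partial_\tau E=T\,[2-(\gamma+1)(VJ+K)\lambda]$. Hence $(\gamma+1)\lambda=2/(VJ+K)+O(\eta)$, and
$$
\partial_\nu E=2V-\frac{2(2V^2J-V^3+KJ)}{VJ+K}+O(\eta)=-\frac{2c^4}{U(VJ+K)}+O(\eta).
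$$
This is again a contradiction.

**Step 2.** Fix $\eta$ as in Step 1. Suppose in addition that $0\le\chi\le\eta$ and $\chi=0$ on $\Sigma$. Since $E>0$ on $\Sigma$, Step 1 excludes a negative minimum of $E-\chi$. Thus $E\ge\chi$.

Take for $\chi$ small multiples of radial bump functions vanishing on $\Sigma$. Center each one at $O$, or on one of $\Sigma_0,\Sigma_w$ with support away from the other, or choose its support away from both. This proves the second assertion.

**Step 3.** Take $\chi=0$. If $\min E\le\eta$, the minimum is attained on $\Sigma$. At $P_1$ we have $E=c_a^2-R^2\ge\delta/C$.

At any other minimum point on $\Sigma$ we have $\partial_rE\le0$ and $v=-(R+\mu)e_r$. So (4.3) gives $\phi_{rr}\le2/(\gamma+1)$. The equation there reads $E\phi_{rr}=c^2\mu/R$, whence $\mu\le CE$. By (2.3),
$$
c_a^2-R^2=E+(\gamma+1)\big(R\mu+\tfrac12\mu^2\big)\le CE .
$$
This proves the first assertion. ∎

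## §5. The stand-off speed and higher regularity

In coordinates with $v=(|v|,0)$, the equation gives $-\det D^2\Psi=\Psi_{12}^2+Ec^{-2}\Psi_{11}^2$. Therefore
$$
|D^2\Psi|^2\le-CE^{-1}\det D^2\Psi .\tag{5.1}
$$
By Lemma 4.3 there is a fixed smooth function $W$ on $\mathbb R$, bounded together with its derivative, such that $w=W(-\zeta\cdot\nu(\alpha))$ on $\Gamma$.

**Lemma 5.1.** $\displaystyle\int_\Omega|\det D^2\Psi|\,d\xi\le C$.

**Proof.** Let $\mathbf p=D\Psi$. The determinant has one sign, and $2\int_\Omega\det D^2\Psi=\oint_{\partial\Omega}\mathbf p\wedge d\mathbf p$. To justify this, remove small discs about $O$ and $P_1$. Their contributions tend to zero along a sequence of radii, since $D^2\Psi\in L^2$.

On $\Sigma_0$ the form $\mathbf p\wedge d\mathbf p$ vanishes. On $\Sigma_w$ it is a constant times $d(\mathbf p\cdot e_w)$. On $\Sigma$ it equals $d(w_a\nu(a)\wedge\mathbf p)+\mu^2d\vartheta$. On $\Gamma$ it equals
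$$
-w^2d\alpha=-d\big[M(\xi,\alpha)\big]+D_\xi M\cdot d\xi,\qquad M(\xi,\alpha)=\int_0^\alpha W(-\zeta\cdot\nu(\beta))^2d\beta .
$$
On each side we have the differential of a bounded function plus a bounded form. The sides have bounded length. ∎

**Lemma 5.2.** $\sigma\ge C^{-1}$.

**Proof.** Choose $r_0>0$, independent of $\delta$, so that $B_{2r_0}$ does not meet $\Sigma$. On $\Gamma$ we have $-C\delta\le\alpha\le a^*$. The formulas for $w_\alpha$ and $k(\alpha)$ extend smoothly to small negative $\alpha$, so $k(\alpha)\ge k_0$ for a fixed $k_0>0$.

Decrease $r_0$ so that $r_0\le k_0/2$. On $\Gamma\cap B_{r_0}$,
$$
U(w)=q_\infty\cos\alpha-\xi\cdot\nu\le U(w_\alpha)-k_0/2 .
$$
Consequently
$$
\partial_n\phi=(w-w_\alpha)\sin(\theta+\alpha)\le-C^{-1}\qquad\text{on }\Gamma\cap B_{r_0}.
$$
On the wall, $\partial_n\phi=0$.

If $\sigma<\varrho<r_0$, the circle $|\xi|=\varrho$ contains an arc in $\overline\Omega$ that joins the wall to $\Gamma$. By the Cauchy–Schwarz inequality, the integral of $|D^2\phi|^2$ over this arc is at least $1/(C\varrho)$. Integrating in $\varrho$, and using (5.1) with Lemmas 4.4 and 5.1, we get
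$$
C^{-1}\log\frac{r_0}\sigma\le\int_{\Omega\cap B_{r_0}}|D^2\phi|^2\le C .
$$
This proves the lemma. ∎

By (4.2), $\Gamma$ now stays a fixed distance from the wall. Extend $\Psi$ to $\Lambda$ by $0$ and $\ell_a$, as in Definition 1.1. The extension is uniformly Lipschitz. Since $\ell_a\ge|\xi-P_1|/C$ on $\Sigma$, it follows that
$$
\operatorname{dist}(\xi,\Gamma)\ge|\xi-P_1|/C\qquad\text{for }\xi\in\Sigma .\tag{5.2}
$$

**Lemma 5.3.** *(i) At any fixed positive distance from $\Sigma\cup\{O\}$, all derivatives of $\Psi$ and $f$ are bounded independently of $\delta$. Near $O$, $D\phi$ is Hölder continuous and $|D\phi|\le C|\xi|^\kappa$, uniformly in $\delta$.*

*(ii) Let $d(\xi)=\operatorname{dist}(\xi,\{O,P_1\})$. There are $\kappa_\delta\in(0,1)$ and $C_\delta$ such that*
$$
|D^2\Psi|\le C_\delta\,d^{\kappa_\delta-1},\qquad |D^3\Psi|\le C_\delta\,d^{-2}.
$$

**Proof. Step 1. Local estimates.** Consider a disc of radius $\varrho_0$, centered in $\overline\Omega$, in which $E\ge\eta$. Suppose that, after an even reflection if necessary, the disc meets the boundary only in $\Gamma$, only in $\Sigma$, or not at all. We claim that on the concentric disc of half the radius
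$$
|D^j\Psi|\le C(j,\eta)\,\varrho_0^{1-j}\qquad(j\ge2).\tag{5.3}
$$

We use Morrey's argument for quasiconformal maps; compare [15, Chapter 12]. In the three cases, respectively, put
$$
F=\big(|D\Psi|-W(-\zeta\cdot\nu(\alpha)),\ \alpha\big),\qquad F=(e_\vartheta\cdot D\psi,\ e_r\cdot D\psi),\qquad F=D\Psi .
$$
In each case $F$ is a smooth function of $(\xi,D\Psi)$. Its Jacobian with respect to $D\Psi$ has a fixed sign and is bounded away from zero. By (5.1), with a fixed choice of sign,
$$
|DF|^2\le C(\eta)(\pm\det DF+1).
$$
In the first two cases $F_1=0$ on the boundary. Flatten the boundary by a bi-Lipschitz map, which for $\Gamma$ is $(\xi_1-f(\xi_2),\xi_2)$.

Let $I(\varrho)$ be the integral of $|DF|^2$ over a half-disc of radius $\varrho$ centered on the boundary. Stokes' formula gives $\int\det DF=\int F_1\,dF_2$, where the last integral is over the semicircle. On the semicircle $|F_1|\le\int|DF|\,ds$. Thus
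$$
I(\varrho)\le C(\eta)\big(\varrho I'(\varrho)+\varrho^2\big).
$$
The same holds for interior discs, after subtracting a constant from $F_1$. By Lemma 5.1, $I$ is bounded, so $I(\varrho)\le C(\eta)(\varrho/\varrho_0)^{2\kappa}$ for some $\kappa>0$. Morrey's growth theorem gives a scale-invariant Hölder estimate for $D\Psi$.

Near $\Gamma$ we now take $\Psi$ as an independent variable in place of $\xi_1$, as Lemma 4.3 allows. This gives a uniformly elliptic quasilinear equation with a smooth, uniformly oblique condition on a flat boundary. The Schauder theory [15, 19] then yields (5.3) in all three cases.

By Lemma 5.2 and (5.2), each point $\xi\ne O,P_1$ is the center of such a disc with $\varrho_0=d(\xi)/C$. Together with Lemma 4.4, this proves the first assertion of (i) and the bound for $D^3\Psi$.

**Step 2. The tip.** Take $F=(\partial_2\phi,\partial_n\phi)$. Then $F_1=0$ on the axis and $F_2=0$ on the wall. So $F_1\,dF_2$ vanishes on both, and $I(\varrho)=\int_{\Omega\cap B_\varrho}|DF|^2$ satisfies $I\le C\varrho I'$ for $\varrho\le C^{-1}$.

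Hence $D\phi$ is uniformly Hölder continuous near $O$, and $|D\phi|\le C|\xi|^\kappa$. Interpolation with (5.3) gives $|D^2\phi|\le C|\xi|^{\kappa/2-1}$.

**Step 3. The point $P_1$.** The convex set $\Omega^0$ lies in $P_1+\mathcal C$, where
$$
\mathcal C=\{e:\ e\cdot\nu(a)\ge0,\ e\cdot e_r(P_1)\le0\}.
$$
Put
$$
M(\xi)=\big(\epsilon\nu(a)-e_r(P_1)\big)\cdot(\xi-P_1)-\epsilon'|\xi-P_1| .
$$
Choose $\epsilon>0$ small, and then $\epsilon'>0$ much smaller. Then $M$ is comparable to $|\xi-P_1|$ on $P_1+\mathcal C$. By (4.1), $b_a\cdot DM<0$ in a fixed neighborhood of $P_1$. By Lemma 4.4,
$$
A^{ij}M_{ij}\le-\delta\epsilon'/(C|\xi-P_1|).
$$
Hence $A^{ij}(M^{1+\kappa})_{ij}<0$ for a small $\kappa=\kappa(\delta)>0$. Also
$$
b_a(P_1)\cdot\nu(\alpha)=N_a\cos(a-\alpha)+L_a\sin(a-\alpha)\ge C^{-1},
$$
so $b_a\cdot\nu>0$ on $\Gamma$ near $P_1$.

Fix a small disc about $P_1$, and choose $K$ so that $\psi\le KM^{1+\kappa}$ on its circle. A positive maximum of $\psi-KM^{1+\kappa}$ in the part of $\overline\Omega$ inside the disc could lie only on $\Gamma\setminus\{P_1\}$. There we would have
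$$
b_a\cdot D\psi\le K\,b_a\cdot DM^{1+\kappa}<0,
$$
contrary to Lemma 4.1(iii). Thus $0\le\psi\le C|\xi-P_1|^{1+\kappa}$. Interpolation with (5.3) gives $|D^2\psi|\le C_\delta|\xi-P_1|^{\kappa/3-1}$. ∎

## §6. Solvability of the cut-off problem

Fix a small $\delta$, and let $\mathcal Z=\mathcal F^{-1}(0)$.

**Lemma 6.1.** *If $p>2$ and $p(1-\kappa_\delta)<2$, then $\mathcal Z$ is compact.*

**Proof.** By (3.3) and Lemmas 4.2 and 4.3, $\partial_y\Psi\le-C^{-1}$. On $\Gamma$ we have $y\ge C^{-1}$, by (4.2) and Lemma 5.2. So both $z=y+\Psi$ and
$$
\partial_yY=(\Psi-y\,\partial_y\Psi)/z^2
$$
lie between positive constants. Also $Yz\le1$, since $\Omega\subset\Omega^0$. With Lemmas 4.3 and 4.4, all the inequalities in (3.5) hold with a uniform margin.

The estimates in Lemma 5.3(ii) transfer to $z$. They give precompactness in $W^{2,p}(Q)$. Every limit point lies in $\mathcal O$, and hence in $\mathcal Z$. ∎

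We use the following standard estimate for polygons [16, Chapters 4 and 5]. Consider an elliptic operator $\tilde A^{ij}\partial_{ij}$ with a Dirichlet or an oblique condition on each side. At each vertex, make a linear change of variables after which $\tilde A=I$ there. Let $\omega$ be the resulting opening. Let $\beta$ be the oriented angle between the two boundary vectors, where the tangent is used for a Dirichlet side. The *exponents* of the vertex are
$$
1+(\beta+j\pi)/\omega,\qquad j\in\mathbb Z .
$$
If $p>2$ and $2-2/p$ is not an exponent of any vertex, then the $W^{2,p}$ norm of a function is bounded by the norms of its data plus its $C^1$ norm. By freezing coefficients, this holds for continuous $\tilde A$ and for boundary vectors in $W^{1-1/p,p}$. The boundary value operator is then semi-Fredholm, and its index is constant under continuous deformations within this class.

**Lemma 6.2.** *If $p>2$ is close enough to $2$, then $D_z\mathcal F$ is Fredholm of index zero at every point of $\mathcal Z$. At the zero with $a=0$ it is invertible.*

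**Proof.** By (3.4), a variation $\dot z$ changes $\Psi$ at a fixed $\xi$ by
$$
\dot\Psi=(1-Y-Y\partial_y\Psi)\,\dot z,
$$
and the factor is positive. Therefore, up to compact terms and nonvanishing factors, $D_z\mathcal F$ consists of $\tilde A^{ij}\partial_{ij}$ and the derivatives along
$$
(1,l_1)\ \text{ on }s=0,\qquad (l_2,1)\ \text{ on }Y=0,\qquad (l_3,-1)\ \text{ on }Y=1 .
$$
Here $\tilde A$ and these three vectors are the images of $A$, $e_2$, $n$ and $b$ under $\xi\mapsto(s,Y)$. We have
$$
1-l_1l_2>0\ \text{at }O,\qquad 1+l_1l_3>0\ \text{at }P_0,\qquad l_3>0\ \text{at }P_1,\qquad l_2=0\ \text{at }P_2 .\tag{6.1}
$$
The first two conditions hold because at $O$ and $P_0$ both vectors are images of inward normals. The third is (4.1), since $b=b_a$ at $P_1$ by Lemma 4.1(iii). The last holds because $n$ is tangent to $\Sigma$ at $P_2$.

Under (6.1), the two boundary vectors are independent at $O$, $P_0$ and $P_1$, and $\beta\in\pi\mathbb Z$ at $P_2$. So an interval $(1,1+\kappa')$ contains no exponent.

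Any two operators that satisfy (6.1) can be joined within this class. First deform $l_1$ linearly to zero in both; the operators with $l_1=0$ form a convex set.

As a model, take the Laplacian on the trapezoid $\{0<x_1<1,\ 0<x_2<1+x_1\}$, with the Dirichlet condition on $x_1=1$ and the Neumann condition elsewhere. Pull it back to $Q$ by $x=(s,(1+s)Y)$. It satisfies (6.1). Its variational solution has no corner singularity with exponent below $4/3$, and the Dirichlet–Neumann right angle is handled by reflection. So for $2<p<3$ it is an isomorphism from $\mathcal X$ onto $\mathcal Y$ [16].

By §4 and §5, $\kappa'$ can be chosen uniformly along the homotopies from all points of $\mathcal Z$ to this model, and independently of $p$. Taking $2-2/p<1+\kappa'$ proves that the index is zero.

For $a=0$, Lemma 4.1(iv) shows that the only possible zero is $\Psi=\ell_0$. It is indeed a cut-off solution, because $u_a=0$ and $\Omega^0\subset B_R$. Since $D^2\ell_0=0$, an element of the kernel satisfies $A^{ij}\dot\Psi_{ij}=0$, homogeneous Neumann conditions on $\Sigma_0\cup\Sigma_w$, and
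$$
\dot\Psi=0\ \text{ on }\Sigma,\qquad b\cdot D\dot\Psi=\dot\Psi\ \text{ on }\Gamma .
$$
Lemma 2.2(i), applied to $\pm\dot\Psi$, and $b\cdot\nu>0$ give $\dot\Psi=0$. ∎

**Proof of Theorem 3.1.** Fix $p$ as in Lemmas 6.1 and 6.2. Fredholm maps are locally proper and $\mathcal Z$ is compact. So $\mathcal Z$ has a neighborhood $\mathcal N$ in $\mathcal O$ such that $\mathcal F$ is Fredholm of index one on $\mathcal N$, is proper on $\overline{\mathcal N}$, and has no zero on the relative boundary $\partial\mathcal N$.

Suppose there is no zero with $a=a^*$. By the Sard–Smale theorem [21], we can choose a regular value arbitrarily close to $0$. If it is close enough, it is attained neither on $\partial\mathcal N$ nor at $a=a^*$. By Lemma 6.2, it is attained exactly once in $\mathcal N$ at $a=0$, and nondegenerately. Its preimage in $\mathcal N$ is then a compact one-dimensional manifold with exactly one boundary point, which is impossible. ∎

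## §7. Proofs of Theorems 1.1–1.3

From now on $\Sigma$ and $P_1$ again refer to the true sonic arc.

**Proof of Theorem 1.1.**

**Step 1. Existence.** Assume (1.6), and apply Theorem 3.1 with $a^*=a$. Extend the cut-off solutions $\Psi^\delta$ to $\Lambda$ by $0$ and $\ell_a$. They are uniformly Lipschitz, and their densities lie between positive constants.

Each $\Psi^\delta$ satisfies the equation away from its shock and its arc, together with the slip and Rankine–Hugoniot conditions. Across the arc the mass flux jumps by $O(\delta)$, by Lemma 4.1(ii). So (1.5) holds up to an error $O(\delta)\sup|\eta|$.

Along a sequence $\delta\to0$, the functions $\Psi^\delta$ and the shocks converge uniformly. By Lemma 5.3(i), the convergence is smooth up to the boundary of the limit domain $\Omega$, away from $\Sigma\cup\{O\}$, and it is $C^1$ near $O$. The gradients converge boundedly almost everywhere, so the limit $\Psi$ satisfies (1.5).

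The remaining properties pass to the limit as follows.

- Lemma 5.2 gives $\sigma>0$. By (4.2) and (5.2), $\Gamma$ avoids the wall and meets $\Sigma$ only at $P_1$.
- The bound $\partial_y\Psi^\delta\le-C^{-1}$ gives $\Psi>0$ in $\overline\Omega\setminus\Gamma$.
- Lemma 4.3 gives the entropy condition, and Lemma 4.4 gives $|v|<c$ in $\overline\Omega\setminus\Sigma$.
- Lemma 4.2 shows that $\alpha$ is nondecreasing along $\Gamma$, with $\alpha(P_0)=0$ and $\alpha\le a$. So $f$ is convex.
- Lemma 4.1 gives $\psi\ge0$. At $P_0$ this says $\sigma\cos a\le k(a)$.

With Lemma 5.3(i), this proves (i) and (ii).

**Step 2. Behavior at the sonic arc.** Let $\alpha_*\le a$ be the limit of $\alpha$ along $\Gamma$ at $P_1$. By (3.1) with $\delta=0$, $U$ tends to
$$
U_*=U_a\cos(a-\alpha_*)-L_a\sin(a-\alpha_*).
$$
On $\Gamma$, (1.4) gives
$$
E=c^2+2h(\rho)-2h(\rho_\infty)-|\zeta|^2 .
$$
By Lemma 2.1 this expression increases strictly with $U$ at fixed $\xi$. It vanishes when $\xi=P_1$ and $U=U_a$. If $\alpha_*<a$, then $U_*<U_a$, and $E$ would be negative near $P_1$. Hence $\alpha_*=a$, and $\Gamma$ is tangent to $S$ at $P_1$.

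Next, (2.3), $E>0$ and $\psi\ge0$ give, near $\Sigma$,
$$
-\psi_r+\frac{|D\psi|^2}{2r}\le C(c_a-r).
$$
Integrating along a radial segment up to $\Sigma$, where $\psi=0$, proves (iii).

**Step 3. Necessity.** Let $\Psi$ be any detached solution, let $a'\in[0,a]$, and put $u=\Psi-\ell_{a'}$. On $\Sigma$,
$$
u=(q_{a'}-q_a)\,\xi\cdot e_w+\text{const}.
$$
If $a'=a$, then $u=0$ on $\Sigma$.

If $a'<a$, then $q_{a'}<q_a$, so the maximum of $u$ over $\Sigma$ is attained only at $P_1$. The derivative of $u$ along $\Gamma$ at $P_1$ is $-w_{a'}\sin(a-a')<0$. Thus $u$ takes larger values on $\Gamma$ just before $P_1$.

In neither case can a positive maximum of $u$ be attained on $\Sigma$. By Lemma 2.2(ii), $u\le0$ in $\overline\Omega$. At the tip this gives
$$
0<\Psi(O)\le\ell_{a'}(O)=w_{a'}k(a'),
$$
which is (1.6). ∎

**Proof of Theorem 1.2.** Take $a=\frac\pi2-\theta$ in Theorem 1.1. Since $k(0)>0$, condition (1.6) says exactly that $k$ has no zero, that is, that there is no steady attached shock. For a supersonic stream this holds when $\theta>\theta_d$. If $q_\infty\le c_\infty$, it holds for every $\theta$, because $U>c_\infty$. ∎

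**Proof of Theorem 1.3.** Since $a_s$ is the smallest zero of $k$, condition (1.6) holds for $a=a_s-\varepsilon$. The state $(\rho_a,u_a)$ depends smoothly on $a$, which gives the statement about the data. The solution from Theorem 1.1 has $\sigma>0$ and $\nabla\Phi(t,x)=D\phi(x/t)$. The decay on bounded sets now follows from Theorem 1.1(ii). ∎
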